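\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\cI}{\mathcal I}
\newcommand{\one}{\mathbf 1}
\newcommand{\bn}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\capa}{\operatorname{Cap}}

\title{The bubble condition for the Ising model\\ on high-dimensional transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

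\begin{document}
\maketitle

\begin{abstract}
Consider the ferromagnetic Ising model on a connected, locally finite, transitive graph $G=(V,E)$, with arbitrary invariant, summable, irreducible couplings. We prove that the \emph{bubble condition}, the standard criterion for mean-field critical behaviour, holds whenever $G$ has at least $23$-dimensional volume growth, and holds on $\Z^d$ whenever $d\geq 8$. The proof uses neither reflection positivity nor a small parameter. More precisely, we show that the sum of the critical two-point function over any set of $n$ vertices is: i) $O(n^{\alpha/d})$ on $\Z^d$ with $d\geq 8$, where $\alpha<4$ and $\alpha\to2$ as $d\to\infty$; ii) $n^{o(1)}$ if $G$ has superpolynomial growth; iii) $O(\log n)$ if $G$ is nonamenable, in which case the critical two-point matrix is also bounded on $L^2(V)$.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an infinite, connected, locally finite simple graph, let $o\in V$, and let $\Gamma$ be a closed group of automorphisms of $G$ acting transitively on $V$. An \textbf{interaction} is a symmetric, $\Gamma$-invariant function $J:V^2\to[0,\infty)$ that vanishes on the diagonal, is positive on the edges of $G$, and has $\sum_xJ(o,x)<\infty$. The basic example is the \textbf{nearest-neighbour} interaction $J(x,y)=\one(x\sim y)$. Any summable, translation-invariant ferromagnet on $\Z^d$ whose couplings generate $\Z^d$ is also an example, on a suitable Cayley graph. For finite $\Lambda\subset V$ and $\beta\geq0$, the \textbf{Ising model} $\langle\cdot\rangle_{\Lambda,\beta}$ is the probability measure on $\{-1,1\}^\Lambda$ with weights proportional to
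\[
\exp\Bigl[\beta\sum_{\{x,y\}\subseteq\Lambda}J(x,y)\sigma_x\sigma_y\Bigr].
\]
Its limit as $\Lambda\uparrow V$ is the \textbf{free state} $\langle\cdot\rangle_\beta$. We define the \textbf{two-point matrix} and the \textbf{susceptibility} by
\[
T_\beta(x,y)=\langle\sigma_x\sigma_y\rangle_\beta\qquad\text{and}\qquad\chi_\beta=\sum_{x\in V}T_\beta(o,x).
\]
Let $\mathsf M(\beta,\mathsf h)$ be the mean of $\sigma_o$ under plus boundary conditions and external field $\mathsf h\geq0$. The \textbf{critical point} is $\beta_c=\inf\{\beta:\mathsf M(\beta,0)>0\}$.

The principle of universality predicts that in high dimensions the details of $G$ and $J$ are irrelevant and the model has \emph{mean-field behaviour}, so that
\begin{equation}
\label{eq:exponents}
\chi_{\beta_c-\eps}\asymp\eps^{-1},\qquad \mathsf M(\beta_c+\eps,0)\asymp\eps^{1/2},\qquad\mathsf M(\beta_c,\eps)\asymp\eps^{1/3}\qquad\text{as $\eps\downarrow0$.}
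\end{equation}
Here $\asymp$ means that the ratio of the two sides is bounded away from $0$ and $\infty$. The usual route to these estimates is through the \textbf{bubble condition}
\[
\sum_{x\in V}T_{\beta_c}(o,x)^2<\infty.
\]
By work of Aizenman, Graham, and Fern\'andez \cite{Aiz,AG,AF}, this condition implies \eqref{eq:exponents} for translation-invariant interactions on $\Z^d$. Schonmann \cite{Sch} extended the implication to the nearest-neighbour model on unimodular transitive graphs, a class containing all Cayley graphs and all amenable transitive graphs. The following is the natural formulation of the prediction in our setting.

\begin{conjecture}
\label{conj:bubble}
If $G$ has at least five-dimensional volume growth, then the bubble condition holds for every interaction on $G$.
\end{conjecture}

On $\Z^d$ with $d\geq5$, Conjecture \ref{conj:bubble} is known in two situations. For \emph{reflection positive} interactions, such as the nearest-neighbour one, it follows from the infrared bound \cite{FSS,FILS}. Reflection positivity is fragile, and can be destroyed by an arbitrarily small finite-range change of $J$. Alternatively, one can assume that the model has a \emph{small parameter}, for example that it is sufficiently spread out, and use the lace expansion \cite{Sak} or the recent method of Duminil-Copin, Markar, Panis, and Slade \cite{DMPS}. To our knowledge there was no dimension in which the conjecture was known for all finite-range interactions.

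Less is known away from $\Z^d$. Recall that $G$ is \textbf{amenable} if it has finite sets of vertices with arbitrarily small boundary-to-volume ratio, and \textbf{nonamenable} otherwise. Mean-field behaviour has been proven for highly nonamenable graphs \cite{Sch}, for certain hyperbolic lattices \cite{Wu}, and for products of trees \cite{HutTrees}. The weaker statement $\mathsf M(\beta_c,0)=0$ was proven by Raoufi \cite{RaoExp} for amenable graphs of exponential growth and by Hutchcroft \cite{HutIsing} for unimodular nonamenable graphs. The latter paper records the mean-field magnetization exponents as a conjecture.

The present work was motivated by the corresponding questions for Bernoulli percolation. Hutchcroft \cite{HutHyp,HutL2} conjectured that the critical two-point matrix of percolation is bounded on $L^2(V)$ whenever $G$ is nonamenable, and this was recently proven in \cite{OAI}. He also suggested in \cite{HutL2} that nonamenability is beside the point, and that large volume growth alone should force mean-field behaviour. Our main result proves that this is so for the Ising model.

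To state it, recall that if the volumes of the balls $B(o,n)$ grow polynomially then, by a theorem of Trofimov \cite{Tro} (see \cite[Theorem 2.1]{TT}), $\Gamma$ has a compact open normal subgroup $H$ such that $\Gamma/H$ is finitely generated and has a torsion-free nilpotent subgroup of finite index. If $r_1,r_2,\ldots$ are the ranks of the lower central quotients of this subgroup, we call $d=\sum_ir_i$ the \textbf{Hirsch length} of $G$. Thus $\Z^d$ has Hirsch length $d$. The Bass--Guivarc'h formula states that $|B(o,n)|\asymp n^D$, where
\begin{equation}
\label{eq:Bass}
D=\sum_iir_i\leq1+\binom d2.
\end{equation}
We say that $G$ has \textbf{superpolynomial growth} if it does not have polynomial growth.

\begin{thm}
\label{thm:bubble}
Let $G$ be a connected, locally finite, transitive graph that has either superpolynomial growth, or polynomial growth and Hirsch length at least $8$. Then the bubble condition holds for every interaction on $G$. In particular, this is the case if $|B(o,n)|\geq cn^{23}$ for some $c>0$ and all $n\geq1$.
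\end{thm}

Together with the implications cited above, this has the following consequence.

\begin{corollary}
The estimates \eqref{eq:exponents} hold for every translation-invariant interaction on $\Z^d$ with $d\geq8$, and for the nearest-neighbour model on every unimodular transitive graph of at least $23$-dimensional volume growth.
\end{corollary}

Theorem \ref{thm:bubble} applies to every Cayley graph of every finitely generated group that is not virtually nilpotent, including the groups of intermediate growth. It does not settle Conjecture \ref{conj:bubble} completely: we prove nothing for graphs of polynomial growth and Hirsch length at most $7$, such as $\Z^5$, $\Z^6$, and $\Z^7$. Nor do we prove the percolation analogue.

We deduce Theorem \ref{thm:bubble} from the following estimates, which take the place of the infrared bound. For each integer $n\geq1$ let
\[
\Phi_\beta(n)=\sup\Bigl\{\sum_{x\in W}T_\beta(o,x):W\subset V,\ |W|\leq n\Bigr\}.
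\]

\begin{thm}
\label{thm:amenable}
Let $G$ be a connected, locally finite, amenable, transitive graph with an interaction $J$.
\begin{enumerate}
\item There are constants $\alpha_d<4$, defined for $d\geq8$ and tending to $2$ as $d\to\infty$, such that if $G$ has polynomial growth and Hirsch length $d\geq 8$ then $\Phi_{\beta_c}(n)=O(n^{\alpha_d/d})$.
\item If $G$ has superpolynomial growth then $\Phi_{\beta_c}(n)=O(n^\eps)$ for every $\eps>0$.
\end{enumerate}
\end{thm}

For comparison, the same quantity for the random walk Green function on $\Z^d$ is of order $n^{2/d}$. In the nonamenable case we obtain the Ising versions of the $L^2$ boundedness conjecture and of the logarithmic bound derived from it in \cite{HutL2}. Unimodularity is not assumed.

\begin{thm}
\label{thm:nonamenable}
Let $G$ be a connected, locally finite, nonamenable, transitive graph with an interaction $J$. Then $\Phi_{\beta_c}(n)=O(\log n)$, and $\|T_{\beta_c}\|_{q\to q}<\infty$ for every $q\in(1,\infty)$.
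\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:bubble} given Theorems \ref{thm:amenable} and \ref{thm:nonamenable}]
In each case $\Phi_{\beta_c}(n)=O(n^a)$ for some $a<1/2$. The $n$th largest value of $T_{\beta_c}(o,\cdot)$ is at most $\Phi_{\beta_c}(n)/n=O(n^{a-1})$, which is square-summable. The last sentence follows from \eqref{eq:Bass}, since $1+\binom72=22$.
\end{proof}

The remainder of the paper is organized as follows.
\begin{enumerate}
\item Section \ref{sec:moment} shows that $(T_\beta f)^2\leq2T_\beta(f\,T_\beta f)$ for all $f\geq0$ and $\beta<\beta_c$. This is a direct consequence of a random current inequality of Aizenman and Duminil-Copin \cite{ADC}.
\item Section \ref{sec:harnack} shows that this is nearly an equality when $f$ is spread over many scales, and deduces mean value and Harnack inequalities. Averaging over scales to obtain concentration is an idea from the proof of mixing for random currents in \cite{ADC}. There, regularity of the two-point function is an input, supplied by reflection positivity. Here the scales are level sets of $T_\beta$ and regularity is the output.
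\item Section \ref{sec:rearrangement} proves a version of the Riesz rearrangement inequality for almost invariant functions on $\Gamma$. In the superpolynomial case this rests on the structure theory of approximate groups \cite{Tao,BGT,Car}.
\item Section \ref{sec:amenable} proves Theorem \ref{thm:amenable}. If $\Phi_\beta(n)/n^{\alpha/d}$ were maximized at a large value of $n$, the Harnack and rearrangement inequalities would let us replace $T_\beta$ by the kernel $|x-y|^{\alpha-d}$ on $\R^d$. For suitable $\alpha$, this kernel violates the inequality of Section \ref{sec:moment}.
\item Section \ref{sec:nonamenable} proves Theorem \ref{thm:nonamenable} by combining the mean value inequality with the spectral gap.
\end{enumerate}

We use the following standard facts, and refer to \cite{DC} for background. Write $\sigma_A=\prod_{x\in A}\sigma_x$. The Griffiths inequalities state that $\langle\sigma_A\rangle_{\Lambda,\beta}$ is non-negative and non-decreasing in $\Lambda$ and in each coupling, and that $\langle\sigma_A\sigma_B\rangle\geq\langle\sigma_A\rangle\langle\sigma_B\rangle$. It follows that the free state is a $\Gamma$-invariant Gibbs measure that is weakly left-continuous in $\beta$. It also follows that there is $\kappa=\kappa(G,J)\in(0,1)$ such that
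\begin{equation}
\label{eq:Griffiths}
T_\beta(x,z)\geq T_\beta(x,y)T_\beta(y,z)\qquad\text{and}\qquad T_\beta(x,y)\geq\kappa^{\dist(x,y)}
\end{equation}
for all $x,y,z\in V$ and $\beta\geq\beta_c/2$. We assume from now on that $G$ has superlinear growth, so that $0<\beta_c<\infty$ by \cite{DGRSY}. Sharpness of the phase transition \cite{ABF,DCT} gives that $\chi_\beta<\infty$ for $\beta<\beta_c$ and that $\chi_{\beta_c}=\infty$.

\section{A second moment inequality}
\label{sec:moment}

We often write $T=T_\beta$. A \textbf{test function} is a finitely supported function $f:V\to[0,\infty)$. We write $Tf(v)=\sum_xT(v,x)f(x)$ and $(f,g)=\sum_xf(x)g(x)$. Products of functions, and inequalities between them, are pointwise.

\begin{prop}
\label{prop:moment}
Let $0<\beta<\beta_c$ and let $f$ be a test function. If $h=T\nu$ for some bounded $\nu:V\to[0,\infty)$, then
\begin{equation}
\label{eq:moment_h}
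\bigl[T(fh)\bigr]^2\leq2h\cdot T\bigl(f\,T(fh)\bigr).
\end{equation}
In particular,
\begin{equation}
\label{eq:moment}
(Tf)^2\leq2\,T(f\,Tf).
\end{equation}
\end{prop}

The value of the constant $2$ will be essential. The main step is the inequality \eqref{eq:ADC} below, which is \cite[Proposition A.3]{ADC}. We include its proof to make clear that it holds for all ferromagnetic couplings.

\begin{proof}
We first work in a finite ball $\Lambda$, with two-point function $T_\Lambda$. A \emph{current} $\bn$ assigns a non-negative integer to each unordered pair of distinct vertices of $\Lambda$. It has weight $\prod_{\{x,y\}}(\beta J(x,y))^{\bn(x,y)}/\bn(x,y)!$, and its \emph{sources} are the vertices $x$ with $\sum_y\bn(x,y)$ odd. Let $\P^{A,B}$ be the law of two independent currents $\bn_1,\bn_2$ with source sets $A$ and $B$, each sampled proportionally to its weight. We write $xy=\{x\}\triangle\{y\}$, and write $x\leftrightarrow y$ if $x$ and $y$ are connected in the support of $\bn_1+\bn_2$. The switching lemma \cite{Aiz,DC} states that
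\begin{equation}
\label{eq:switching}
T_\Lambda(v,z)\,\P^{vz,\emptyset}(x\leftrightarrow z,\ \mathcal E)=T_\Lambda(v,x)T_\Lambda(x,z)\,\P^{vx,xz}(\mathcal E)
\end{equation}
for every event $\mathcal E$ determined by $\bn_1+\bn_2$.

Fix $v,x,y,z\in\Lambda$ and let $S$ be the cluster of $y$ in $\bn_1+\bn_2$. Set $a=T_{\Lambda\setminus S}(v,x)/T_\Lambda(v,x)$ and $b=T_{\Lambda\setminus S}(x,z)/T_\Lambda(x,z)$, where $T_{\Lambda\setminus S}$ is zero if either argument lies in $S$. Then $a,b\in[0,1]$ by the Griffiths inequalities. Fixing $S$ and summing over the currents in $\Lambda\setminus S$ gives
\[
\P^{vx,xz}(x\nleftrightarrow y)=\E^{\emptyset,\emptyset}[ab],\qquad\P^{vx,\emptyset}(x\nleftrightarrow y)=\E^{\emptyset,\emptyset}[a],\qquad\P^{\emptyset,xz}(x\nleftrightarrow y)=\E^{\emptyset,\emptyset}[b].
\]
Since $1-ab\leq(1-a)+(1-b)$, we obtain $\P^{vx,xz}(x\leftrightarrow y)\leq\P^{vx,\emptyset}(x\leftrightarrow y)+\P^{\emptyset,xz}(x\leftrightarrow y)$. Applying \eqref{eq:switching} to each of these three terms yields
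\begin{equation}
\label{eq:ADC}
T_\Lambda(v,z)\,\P^{vz,\emptyset}(x\leftrightarrow z,\ y\leftrightarrow z)\leq T_\Lambda(v,y)T_\Lambda(y,x)T_\Lambda(x,z)+T_\Lambda(v,x)T_\Lambda(x,y)T_\Lambda(y,z).
\end{equation}

Now consider $X=\sum_xf(x)\one(x\leftrightarrow z)$ under $\P^{vz,\emptyset}$. Its mean is given by \eqref{eq:switching} and its second moment is bounded by \eqref{eq:ADC}. Using $(\E X)^2\leq\E X^2$ and letting $\Lambda\uparrow V$, we find that
\[
\Bigl[\sum_xT(v,x)f(x)T(x,z)\Bigr]^2\leq2\,T(v,z)\sum_{x,y}T(v,x)f(x)T(x,y)f(y)T(y,z).
\]
Taking square roots, summing against $\nu(z)$, and applying Cauchy--Schwarz gives \eqref{eq:moment_h}. Since $G$ is transitive and $\chi_\beta<\infty$, the choice $\nu\equiv1/\chi_\beta$ gives $h\equiv1$ and hence \eqref{eq:moment}.
\end{proof}

\section{Mean value and Harnack inequalities}
\label{sec:harnack}

For $\lambda\in(0,1]$ and $v\in V$ we define
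\[
A_\lambda(v)=\{x:T_\beta(v,x)\geq\lambda\}\qquad\text{and}\qquad m(\lambda)=m_\beta(\lambda)=\sum_{x\in A_\lambda(v)}T_\beta(v,x).
\]
By transitivity, neither $m(\lambda)$ nor $|A_\lambda|:=|A_\lambda(v)|$ depends on $v$, and we have $\lambda|A_\lambda|\leq m(\lambda)\leq|A_\lambda|$. Let $T^{\geq\lambda}$ be the matrix obtained from $T$ by replacing all entries smaller than $\lambda$ by zero. It is symmetric and has row sums $m(\lambda)$.

Suppose that $\beta\in[\beta_c/2,\beta_c)$. The rows of $T$ are rearrangements of one another, so that $m(\lambda)=\Phi_\beta(|A_\lambda|)$ and
\begin{equation}
\label{eq:bathtub}
Tu\leq\Phi_\beta(n)\quad\text{everywhere, whenever $0\leq u\leq1$ and $\|u\|_1\leq n$.}
\end{equation}
For $N\geq2$, a \textbf{ladder of length $N$} is a sequence $\lambda_1,\ldots,\lambda_N\in(0,1]$ such that, with $\lambda_0=1$,
\[
m(\lambda_j)\geq N\,m(\lambda_{j-1}/N)\qquad\text{for every $1\leq j\leq N$.}
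\]
Such a sequence is decreasing, and we call $\lambda_*=\lambda_N/N$ its \textbf{foot}. Given a ladder, we define
\[
F_y(x)=\frac1N\sum_{j=1}^N\frac{\one(T(y,x)\geq\lambda_j)}{m(\lambda_j)}.
\]
Note that $F_y(x)=F_x(y)$, that $TF_y(y)=1$, and that $TF_y\leq1$ by \eqref{eq:bathtub}. The following proposition is the main result of this section.

\begin{prop}
\label{prop:harnack}
Let $\beta\in[\beta_c/2,\beta_c)$ and suppose that we are given a ladder of length $N$ with foot $\lambda_*$. Let $y,v\in V$, let $\delta=4N^{-1/2}/T(y,v)$, and let $g$ be a test function such that $h:=Tg\leq1$.
\begin{enumerate}
\item \emph{(Mean value inequality.)} We have $h(v)\leq T(F_yh)(v)+T^{\geq\lambda_*}g(v)+4\sqrt\delta$.
\item \emph{(Harnack inequality.)} If $h(y)=1$ and $\|g\|_\infty\leq1/(Nm(\lambda_*))$, then $h(v)\geq1-5\delta$.
\end{enumerate}
\end{prop}

For the proof we write $F=F_y$ and $w=TF$. We begin by showing that $F$ nearly achieves equality in \eqref{eq:moment} at $y$.

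\begin{lemma}
\label{lem:ladder}
In the setting of Proposition \ref{prop:harnack}, the following hold everywhere on $V$:
\begin{equation}
\label{eq:reverse}
T(gw)\leq T^{\geq\lambda_*}g+\frac1N\qquad\text{and}\qquad2\,T(Fw)\leq1+\frac3N.
\end{equation}
\end{lemma}

\begin{proof}
Let $f_j=\one_{A_{\lambda_j}(y)}/m(\lambda_j)$, so that $F=\frac1N\sum_jf_j$, $Tf_j\leq1$, and $\|f_j\|_1\leq1/\lambda_j$. Fix $z\in V$ and split the sum $T(g\,Tf_j)(z)=\sum_xT(z,x)g(x)Tf_j(x)$ according to whether or not $T(z,x)\geq\lambda_j/N$. Since $(g,Tf_j)=(Tg,f_j)\leq\|f_j\|_1$, we obtain
\begin{equation}
\label{eq:split}
T(g\,Tf_j)(z)\leq T^{\geq\lambda_j/N}g(z)+\frac{\lambda_j}N(g,Tf_j)\leq T^{\geq\lambda_j/N}g(z)+\frac1N.
\end{equation}
Averaging over $j$ gives the first claim. For $k>j$, taking $g=f_k$ in \eqref{eq:split} gives
\[
T(f_k\,Tf_j)\leq\frac{m(\lambda_j/N)}{m(\lambda_k)}+\frac1N\leq\frac2N.
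\]
For $k\leq j$ we use the trivial bound $T(f_k\,Tf_j)\leq1$. Thus
\[
2\,T(Fw)\leq\frac2{N^2}\left[\frac{N(N+1)}2+\frac{N(N-1)}2\cdot\frac2N\right]\leq1+\frac3N.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:harnack}]
Both claims are trivial unless $\delta\leq1/2$, which we assume. Note that $4/N\leq\delta$ and that $2/N+\sqrt{3/N}\leq\delta\,T(y,v)$.

For $z\in V$, consider the symmetric bilinear form
\[
Q_z(f,f')=T(f\,Tf')(z)+T(f'\,Tf)(z)-Tf(z)\,Tf'(z).
\]
By \eqref{eq:moment}, $Q_z(F+tg,F+tg)\geq0$ for all $t\geq0$. Since $Q_z(g,g)\leq2h(z)-h(z)^2\leq1$, it follows that $Q_z(F,g)\geq-Q_z(F,F)^{1/2}$. Bounding $Q_z(F,F)$ by \eqref{eq:reverse}, we obtain
\begin{equation}
\label{eq:polarized}
w(z)\,Tg(z)\leq T(F\,Tg)(z)+T(gw)(z)+\sqrt{1+3/N-w(z)^2}.
\end{equation}
This holds for every $z\in V$ and every test function $g$ with $Tg\leq1$.

We first apply \eqref{eq:polarized} with $z=y$ and with $\one_v$ in place of $g$. As $w(y)=1$, this gives
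\[
T(y,v)\leq\sum_xT(y,x)F(x)T(x,v)+T(y,v)w(v)+\sqrt{3/N}.
\]
In the sum, the terms with $T(x,v)<1/N$ contribute at most $w(y)/N=1/N$. The other terms contribute at most $\|F\|_\infty m(1/N)\leq m(1/N)/m(\lambda_1)\leq1/N$. Hence
\begin{equation}
\label{eq:wflat}
w(v)\geq1-\delta.
\end{equation}
Now apply \eqref{eq:polarized} with $z=v$. By \eqref{eq:reverse} and \eqref{eq:wflat},
\[
h(v)\leq T(Fh)(v)+T^{\geq\lambda_*}g(v)+\delta+\frac1N+\sqrt{\frac3N+2\delta},
\]
and the last three terms sum to at most $4\sqrt\delta$. This proves the first claim.

For the second claim, the hypothesis on $\|g\|_\infty$ gives $T^{\geq\lambda_*}g\leq1/N$. Applying \eqref{eq:polarized} with $z=y$ and using \eqref{eq:reverse}, we find that
\[
T\bigl(F(1-h)\bigr)(y)=1-T(Fh)(y)\leq\frac2N+\sqrt{\frac3N}\leq\delta\,T(y,v).
\]
Since $F(1-h)\geq0$ and $T(y,x)\geq T(y,v)T(v,x)$, it follows that $T(F(1-h))(v)\leq\delta$. Together with \eqref{eq:wflat} this gives $T(Fh)(v)\geq1-2\delta$. Finally, \eqref{eq:moment_h} and the bound $T(Fh)\leq w$ yield
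\[
(1-2\delta)^2\leq2h(v)\,T(Fw)(v)\leq(1+\delta)h(v),
\]
which implies that $h(v)\geq1-5\delta$.
\end{proof}

We say that $T_{\beta_c}$ \textbf{decays} if $T_{\beta_c}(o,x)\to0$ as $x\to\infty$. In this case ladders are easy to find. We will prove that $T_{\beta_c}$ decays separately in the amenable and nonamenable cases.

\begin{lemma}
\label{lem:ladders_exist}
Suppose that $T_{\beta_c}$ decays and let $N\geq2$. Then there is $C<\infty$ such that every $\beta<\beta_c$ sufficiently close to $\beta_c$ admits a ladder of length $N$ with $m_\beta(\lambda_*)\leq C$.
\end{lemma}

\begin{proof}
The function $m_{\beta_c}$ is finite, and tends to $\chi_{\beta_c}=\infty$ as $\lambda\downarrow0$. We can therefore choose $\lambda_1,\ldots,\lambda_N\in(0,1/2]$ with $m_{\beta_c}(2\lambda_j)>Nm_{\beta_c}(\lambda_{j-1}/N)$ for each $j$. We have $m_\beta\leq m_{\beta_c}$, and $\lim_{\beta\uparrow\beta_c}m_\beta(\lambda)\geq m_{\beta_c}(2\lambda)$ by left-continuity. Thus this sequence is a ladder for all $\beta$ close to $\beta_c$, and we may take $C=m_{\beta_c}(\lambda_*)$.
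\end{proof}

\section{A rearrangement inequality}
\label{sec:rearrangement}

The Ising model plays no role in this section, throughout which $G$ is amenable. With the topology of pointwise convergence, $\Gamma$ is a totally disconnected, locally compact group. It is amenable and unimodular by a theorem of Soardi and Woess \cite{SW}. Let $\mu$ be the Haar measure giving mass $1$ to the stabilizer of $o$. For non-negative functions on $\Gamma$, or on any other unimodular group, we write
\[
[f,g,u]=\iint f(\gamma)\,g(\zeta)\,u(\gamma\zeta)\,\mathrm d\mu(\gamma)\,\mathrm d\mu(\zeta).
\]

Let $\B_s\subset\R^d$ be the centred Euclidean ball of \emph{volume} $s$, and let $I_d(x,y,z)=[\one_{\B_x},\one_{\B_y},\one_{\B_z}]$. A convolution of radially non-increasing functions is radially non-increasing, so $I_d$ is non-decreasing and concave in each variable separately. It is also homogeneous of degree $2$. The Riesz rearrangement inequality \cite[Chapter 3]{LL} states that $[f,g,u]$ does not decrease when functions on $\R^d$ are replaced by their symmetric decreasing rearrangements. It implies that
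\begin{equation}
\label{eq:Riesz}
[f,g,u]\leq I_d(\|f\|_1,\|g\|_1,\|u\|_1)\qquad\text{for all integrable $f,g,u:\R^d\to[0,1]$.}
\end{equation}
This fails on $\Z^d$, where the three functions may concentrate on a subgroup of smaller rank. The next proposition says that it is enough to smooth one of them. We write $\pi*w(\gamma)=\int w(\zeta^{-1}\gamma)\,\mathrm d\pi(\zeta)$.

\begin{prop}
\label{prop:rearrangement}
Let $G$ be amenable and let $d\geq1$. Suppose that $G$ has either superpolynomial growth, or polynomial growth and Hirsch length $d$. Then for every $\eps>0$ there is a compactly supported probability measure $\pi$ on $\Gamma$ such that
\[
[f,g,\pi*w]\leq I_d(\|f\|_1,\|g\|_1,\|w\|_1)+\eps n^2
\]
for all $n>0$ and all continuous, compactly supported $f,g,w:\Gamma\to[0,1]$ of $L^1$ norm at most $n$.
\end{prop}

\subsection{Polynomial growth}

We first treat nilpotent groups by symmetrizing one central direction at a time, in the spirit of the proof of the sharp Young inequality for nilpotent Lie groups by Klein and Russo \cite{KR}.

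\begin{lemma}
\label{lem:nilpotent}
Let $L$ be a finitely generated, torsion-free nilpotent group of Hirsch length $d$, equipped with counting measure. There exist $s_1,\ldots,s_d\in L$ such that all finitely supported $f,g,u:L\to[0,1]$ satisfy
\[
[f,g,u]\leq I_d(\|f\|_1,\|g\|_1,\|u\|_1)+\|f\|_1\sum_{l=1}^d\|u(s_l\,\cdot)-u\|_1.
\]
\end{lemma}

\begin{proof}
Choose a Mal'cev basis $s_1,\ldots,s_d$. Thus the subgroups $Z_l$ generated by $s_1,\ldots,s_l$ are normal, $Z_d=L$, and $Z_l/Z_{l-1}$ is an infinite cyclic central subgroup of $L/Z_{l-1}$. Let $L_l=(L/Z_l)\times\R^l$, so that $L_0=L$, $L_d=\R^d$, and $L_l=(L_{l-1}/s_l^{\Z})\times\R$.

Fix $l$ and write $s=s_l$. Given an integrable $f:L_{l-1}\to[0,1]$, define $f^\sharp:L_l\to[0,1]$ by letting $f^\sharp(s^\Z a,\cdot)$ be the symmetric decreasing rearrangement of the step function $t\mapsto f(s^{\lfloor t\rfloor}a)$. This does not depend on the representative $a$. The map $f\mapsto f^\sharp$ preserves the $L^1$ norm and commutes with left translation by elements of $L$. It is a contraction in $L^1$ by \cite[Theorem 3.5]{LL}. For functions $f,g,u$ on $L_{l-1}$ and $a,b\in L_{l-1}$ we have
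\[
\sum_{i,j\in\Z}f(s^ia)g(s^jb)\frac{u(s^{i+j}ab)+u(s^{i+j+1}ab)}2=\iint_{\R^2}f(s^{\lfloor t\rfloor}a)\,g(s^{\lfloor t'\rfloor}b)\,u(s^{\lfloor t+t'\rfloor}ab)\,\mathrm dt\,\mathrm dt'.
\]
Apply the Riesz inequality on $\R$ to the right side and integrate over the cosets of $a$ and $b$. Since $s$ is central, this gives $\frac12[f,g,u]+\frac12[f,g,u(s\,\cdot)]\leq[f^\sharp,g^\sharp,u^\sharp]$. As $g\leq1$, we deduce that
\[
[f,g,u]\leq[f^\sharp,g^\sharp,u^\sharp]+\|f\|_1\|u(s\,\cdot)-u\|_1.
\]
The lemma follows by applying this for $l=1,\ldots,d$ in turn, using the contraction property to bound each error in terms of the original function $u$, and finishing with \eqref{eq:Riesz}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rearrangement} for polynomial growth]
Let $H$ be the compact open normal subgroup given by Trofimov's theorem. The claim is unaffected by rescaling $\mu$, so we may suppose that $\mu(H)=1$. If $\pi$ is $H$-invariant then so is $\pi*w$, and $[f,g,\pi*w]$ is unchanged when $f$, $g$, and $w$ are averaged over cosets of $H$. It therefore suffices to prove the claim on the discrete group $\Gamma/H$.

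Let $L$ be a torsion-free nilpotent normal subgroup of $\Gamma/H$ of finite index $q$, with coset representatives $\gamma_1,\ldots,\gamma_q$. Let $\pi$ be uniform on $\bigcup_jD\gamma_j$, where $D\subset L$ is a F{\o}lner set with $\sum_l|s_lD\triangle D|\leq\eps|D|$. Then $u=\pi*w$ has mass $\|w\|_1/q$ on each coset of $L$, and $\sum_l\|u(s_l\,\cdot)-u\|_1\leq\eps n$. For $x\in L$ define
\[
f_i(x)=f(x\gamma_i),\qquad g_{ij}(x)=g(\gamma_i^{-1}x\gamma_j),\qquad u_j(x)=u(x\gamma_j).
\]
Lemma \ref{lem:nilpotent} gives
\[
[f,g,u]=\sum_{i,j}[f_i,g_{ij},u_j]\leq\sum_{i,j}I_d\bigl(\|f_i\|_1,\|g_{ij}\|_1,\|w\|_1/q\bigr)+\eps n^2.
\]
We have $\sum_j\|g_{ij}\|_1=\|g\|_1$ for each $i$, and $\sum_i\|f_i\|_1=\|f\|_1$. By concavity in the second variable and then the first, the last sum is at most $q^2I_d(\|f\|_1/q,\|g\|_1/q,\|w\|_1/q)=I_d(\|f\|_1,\|g\|_1,\|w\|_1)$.
\end{proof}

\subsection{Superpolynomial growth}

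A \textbf{$K$-approximate group} is a symmetric set $D$ containing the identity such that $D^2$ is covered by $K$ left translates of $D$. We use the following three theorems, in each of which $K'$ depends only on $K$.
\begin{enumerate}
\item[(a)] (Tao \cite[Section 5]{Tao}.) Let $X,Y$ be non-empty, open, precompact subsets of a unimodular locally compact group with $\|\one_X*\one_Y\|_2^2\geq K^{-1}\mu(X)^{3/2}\mu(Y)^{3/2}$. Then there are an open, precompact $K'$-approximate group $D$ and an element $\gamma$ with $\mu(X\cap\gamma D)\geq\mu(X)/K'$.
\item[(b)] (Carolino \cite{Car}; see also \cite{TT}.) An open, precompact $K$-approximate group in a locally compact group is covered by $K'$ left cosets of a closed subgroup $L_0$ that has a compact normal subgroup $H_0$ for which $L_0/H_0$ is a Lie group.
\item[(c)] (Breuillard, Green, and Tao \cite[Theorem 1.6]{BGT}.) A finite $K$-approximate group is covered by $K'$ left cosets of a subgroup that has a finite normal subgroup with finitely generated nilpotent quotient.
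\end{enumerate}
Theorem (b) is not needed when $\Gamma$ is discrete.

\begin{lemma}
\label{lem:structure}
If $X,Y\subset\Gamma$ satisfy the hypothesis of \emph{(a)}, then $\mu(X\cap\gamma L)\geq\mu(X)/K''$ for some $\gamma\in\Gamma$ and some open subgroup $L$ that has a compact open normal subgroup with finitely generated nilpotent quotient. Here $K''$ depends only on $K$.
\end{lemma}

\begin{proof}
Take $D$ from (a), and then $L_0$ and $H_0$ from (b). The subgroup $L_0$ has positive measure and is therefore open. The Lie group $L_0/H_0$ is totally disconnected and is therefore discrete. Any left translate of $D$ meets any left coset of $L_0$ inside a left translate of $D_0:=D^2\cap L_0$. It follows that $D$ and $D_0^2\subseteq D^4\cap L_0$ are both covered by boundedly many left translates of $D_0$. In particular, the image of $D_0$ in $L_0/H_0$ is a finite approximate group with bounded parameter. Apply (c) to it and let $L$ be the preimage of the resulting subgroup. Then $D$ is covered by boundedly many left cosets of $L$, and the claim follows.
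\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rearrangement} for superpolynomial growth]
We show that $[f,g,\pi*w]\leq\eps n^2$. The compact set $S=\{\gamma:\dist(o,\gamma o)\leq1\}$ is symmetric and generates $\Gamma$. Let $R$ be a large integer, to be chosen as a function of $\eps$. Since $\Gamma$ is amenable, there is a compactly supported probability measure $\pi$ with $|\pi(sD)-\pi(D)|\leq1/R$ for all $s\in S^R$ and all Borel sets $D$.

Let $u=\pi*w$ and suppose for contradiction that $[f,g,u]>\eps n^2$. The sets $X=\{u>\eps/4\}$ and $Y=\{g>\eps/4\}$ are open and precompact, and have measure at most $4n/\eps$. Discarding the parts of $u$ and $g$ outside these sets costs at most $\eps n^2/4$ each, so that
\[
\eps n^2/2\leq[f,\one_Y,\one_X]=\int f\cdot(\one_X*\one_{Y^{-1}})\,\mathrm d\mu.
\]
The right side is at most $n\mu(X)$, and is at most $n^{1/2}\|\one_X*\one_{Y^{-1}}\|_2$ by Cauchy--Schwarz. Hence $\mu(X)\geq\eps n/2$, and Lemma \ref{lem:structure} applies to $X$ and $Y^{-1}$ with $K$ depending only on $\eps$. We obtain a coset $\gamma L$ such that
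\[
\eta n\leq\int_{\gamma L}u\,\mathrm d\mu=\int w(a)\,\pi(\gamma La^{-1})\,\mathrm d\mu(a),
\]
where $\eta>0$ depends only on $\eps$, and in particular not on $R$. Thus some set $D=\gamma La^{-1}$, which is a left coset of $aLa^{-1}$, has $\pi(D)\geq\eta$.

If $L$ had finite index in $\Gamma$ then it would act properly and cocompactly on $G$, so that $G$ would be quasi-isometric to a finitely generated nilpotent group and have polynomial growth. So $L$ has infinite index. Since $S$ generates $\Gamma$, there are at least $R$ distinct cosets among the sets $sD$ with $s\in S^R$. Each has $\pi$-measure at least $\eta-1/R$, which is impossible if we choose $R>2/\eta$.
\end{proof}

\section{Amenable graphs}
\label{sec:amenable}

For $0<\alpha<d$, let $k_\alpha$ be the multiple of $|x|^{\alpha-d}$ on $\R^d$ such that $\int_{\B_s}k_\alpha=s^{\alpha/d}$ for all $s$, and define
\[
\cI(d,\alpha)=[k_\alpha\one_{\B_1},k_\alpha,\one_{\B_1}].
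\]
The condition $\cI(d,\alpha)<1/2$ says precisely that convolution with $k_\alpha$ violates \eqref{eq:moment} at the origin when $f$ is the indicator of a centred ball. Theorem \ref{thm:amenable} will be deduced from the following proposition.

\begin{prop}
\label{prop:amenable}
Let $G$ and $d$ be as in Proposition \ref{prop:rearrangement}, and let $0<\alpha<d$. If $\cI(d,\alpha)<1/2$ then $\Phi_{\beta_c}(n)=O(n^{\alpha/d})$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:amenable} given Proposition \ref{prop:amenable}]
Rescaling so that the ball has radius $1$ and using polar coordinates, we have
\[
\cI(d,\alpha)=\int_0^1\int_0^2\P\bigl(|r\theta+s\theta'|\leq1\bigr)\,\alpha s^{\alpha-1}\,\mathrm ds\;\alpha r^{\alpha-1}\,\mathrm dr,
\]
where $\theta,\theta'$ are independent and uniform on the unit sphere. This is continuous in $\alpha$. As $d\to\infty$ we have $\theta\cdot\theta'\to0$ in probability, so $\cI(d,\alpha)$ tends to the area of $\{x,y\geq0:x^{2/\alpha}+y^{2/\alpha}\leq1\}$. This area is less than $1/2$ for every $\alpha>2$.

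We next compute $\cI(d,4)$ for $d\geq5$. Let $U(x)=\int_{|y|\leq1}|x-y|^{4-d}\,\mathrm dy$ and let $\omega$ be the area of the unit sphere, so that $U(0)=\omega/4$. Since $\Delta|x|^{4-d}=-2(d-4)|x|^{2-d}$, the formula for the Newtonian potential of a ball gives $\Delta U=-(d-4)\,\omega\,(1-\frac{d-2}dr^2)$ for $r=|x|<1$. As $U$ is radial,
\[
\frac{U(x)}{U(0)}=1-\frac{2(d-4)}dr^2+\frac{(d-4)(d-2)}{d(d+2)}r^4\qquad\text{for $r<1$.}
\]
Integrating against $4r^3\,\mathrm dr$ yields
\[
\cI(d,4)=1-\frac{4(d-4)}{3d}+\frac{(d-4)(d-2)}{2d(d+2)}=\frac{d^2+10d+88}{6d(d+2)}.
\]
This is less than $1/2$ exactly when $d^2-2d>44$, that is, when $d\geq8$. We can therefore choose $\alpha_d<4$ for $d\geq8$ with $\cI(d,\alpha_d)<1/2$ and $\alpha_d\to2$. Both claims now follow from Proposition \ref{prop:amenable}, since $d$ may be taken arbitrarily large in the superpolynomial case.
\end{proof}

We now fix $G$, $d$, and $\alpha$ satisfying the hypotheses of Proposition \ref{prop:amenable}, and write $a=\alpha/d\in(0,1)$. For $\beta<\beta_c$, list the vertices as $x_1,x_2,\ldots$ so that $t_k=T(o,x_k)$ is non-increasing. Let $W_k=\{x_1,\ldots,x_k\}$ and $b_k=t_k-t_{k+1}$. Then
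\[
T(o,\cdot)=\sum_{k\geq1}b_k\one_{W_k}\qquad\text{and}\qquad\Phi(s)=\sum_{k\geq1}b_k\min\{k,s\},
\]
where we extend $\Phi=\Phi_\beta$ to $[0,\infty)$ by linear interpolation. For an integer $K\geq2$, we call an integer $n\geq1$ a \textbf{$K$-peak} if it maximizes $\Phi(k)/k^a$ over the integers $1\leq k\leq Kn$. Since $s^a$ is concave, a $K$-peak satisfies
\begin{equation}
\label{eq:peak}
\Phi(s)\leq(s/n)^a\,\Phi(n)\qquad\text{for all real $0\leq s\leq Kn$.}
\end{equation}
The next lemma shows that the Harnack inequality must fail at a peak.

\begin{lemma}
\label{lem:peak}
There exist $K\geq2$, $r<\infty$, and $\delta>0$ such that if $0<\beta<\beta_c$ and $n$ is a $K$-peak, then $T\one_{W_n}(v)<(1-\delta)\Phi(n)$ for some $v\in B(o,r)$.
\end{lemma}

\begin{proof}
Write $\theta=K^{-a}+K^{a-1}$. Choose $K$ large and then $\eps,\delta>0$ small so that
\begin{equation}
\label{eq:constants}
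\cI(d,\alpha)+2\theta+\eps K^4<\tfrac12(1-\delta)^2.
\end{equation}
Take $\pi$ from Proposition \ref{prop:rearrangement}, and take $r$ such that $\dist(o,\gamma o)\leq r$ on the support of $\pi$.

Suppose that $n$ is a $K$-peak for which the conclusion fails, and write $\phi=\Phi(n)$. We identify a function $f$ on $V$ with the function $\gamma\mapsto f(\gamma o)$ on $\Gamma$, which has the same $L^1$ norm. Consider the test function
\[
u=\pi*\one_{W_n}=\int\one_{\gamma W_n}\,\mathrm d\pi(\gamma).
\]
We have $0\leq u\leq1$ and $\|u\|_1=n$, so that $Tu\leq\phi$ by \eqref{eq:bathtub}. Our assumption gives $Tu(o)=\int T\one_{W_n}(\gamma^{-1}o)\,\mathrm d\pi(\gamma)\geq(1-\delta)\phi$. Write $c=T(o,\cdot)$ and note that $\int c(\zeta)u(\gamma\zeta)\,\mathrm d\mu(\zeta)=Tu(\gamma o)$. Then \eqref{eq:moment} gives
\begin{equation}
\label{eq:lower}
\tfrac12(1-\delta)^2\phi^2\leq T(u\,Tu)(o)=[cu,c,u].
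\end{equation}

To bound the right side, we first discard the scales far from $n$. Let $c'=\sum'_kb_k\one_{W_k}$, where $\sum'$ denotes a sum over $n/K\leq k<Kn$. By \eqref{eq:peak}, for every $\gamma\in\Gamma$,
\[
\int(c-c')(\zeta)\,u(\gamma\zeta)\,\mathrm d\mu(\zeta)\leq\sum_{k<n/K}kb_k+n\sum_{k\geq Kn}b_k\leq\Phi(n/K)+\frac{\Phi(Kn)}K\leq\theta\phi.
\]
Together with the bound $Tu\leq\phi$, this shows that $[cu,c-c',u]$ and $[(c-c')u,c',u]$ are each at most $\theta\phi^2$. Thus $[cu,c,u]\leq[c'u,c',u]+2\theta\phi^2$.

Next we pass to $\R^d$. For $j,k<Kn$, Proposition \ref{prop:rearrangement} gives
\[
[\one_{W_j}u,\one_{W_k},u]\leq I_d(\min\{j,n\},k,n)+\eps K^2n^2.
\]
We multiply by $b_jb_k$ and sum, using that $\sum'_kb_k\leq\Phi(n/K)/(n/K)\leq K\phi/n$. Writing $c^*=\sum'_kb_k\one_{\B_k}$, we obtain
\[
[c'u,c',u]\leq[c^*\one_{\B_n},c^*,\one_{\B_n}]+\eps K^4\phi^2.
\]

Finally, let $c^\circ=\phi n^{-a}k_\alpha$. By \eqref{eq:peak} we have $\int_{\B_s}c^*\leq\Phi(\min\{s,Kn\})\leq\int_{\B_s}c^\circ$ for every $s>0$. Hence $\int c^*\psi\leq\int c^\circ\psi$ for every radially non-increasing $\psi\geq0$. Applying this first with $\psi=(c^*\one_{\B_n})*\one_{\B_n}$ and then with $\psi=\one_{\B_n}\cdot(c^\circ*\one_{\B_n})$ gives
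\[
[c^*\one_{\B_n},c^*,\one_{\B_n}]\leq[c^\circ\one_{\B_n},c^\circ,\one_{\B_n}]=\cI(d,\alpha)\,\phi^2,
\]
where the equality is by scaling. Altogether $[cu,c,u]\leq(\cI(d,\alpha)+2\theta+\eps K^4)\phi^2$, which contradicts \eqref{eq:constants} and \eqref{eq:lower}.
\end{proof}

Fix $K$, $r$, and $\delta$ as in Lemma \ref{lem:peak}, and fix $N\geq2$ with $20N^{-1/2}\kappa^{-r}\leq\delta$. The function $g=\one_{W_n}/\Phi(n)$ has $Tg\leq1=Tg(o)$. Comparing Lemma \ref{lem:peak} with the Harnack inequality of Proposition \ref{prop:harnack}, we conclude that, for every $\beta\in[\beta_c/2,\beta_c)$,
\begin{equation}
\label{eq:peaks_small}
\Phi(n)<N\,m(\lambda_*)\quad\text{whenever $n$ is a $K$-peak and $\lambda_*$ is the foot of a ladder of length $N$.}
\end{equation}
It remains to show that ladders exist. We will use a theorem of Raoufi \cite{RaoGibbs}: for any interaction on an amenable transitive graph and any $\beta$, the free state is a convex combination of the plus and minus states.

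\begin{lemma}
\label{lem:decay_amenable}
Under the hypotheses of Proposition \ref{prop:amenable}, $T_{\beta_c}$ decays.
\end{lemma}

\begin{proof}
Suppose not. Then $\Phi_{\beta_c}(k)/k$ decreases to a positive limit. We can therefore choose $n_0$ such that $\Phi_{\beta_c}(2k)>2^a\Phi_{\beta_c}(k)$ for all $k\geq n_0$, and $\Phi_{\beta_c}(k)/k^a<\Phi_{\beta_c}(n_0)/n_0^a$ for all $k<n_0$. Since $\Phi_\beta\uparrow\Phi_{\beta_c}$ pointwise, the second property also holds for all $\beta<\beta_c$ close to $\beta_c$. For such $\beta$, let $n=n(\beta)$ be the least $K$-peak with $n\geq n_0$. It exists because $\Phi_\beta\leq\chi_\beta$, so that $\Phi_\beta(k)/k^a$ has a global maximizer. The first property of $n_0$ implies that $n(\beta)\to\infty$, and hence that $\Phi_\beta(n)\to\infty$, as $\beta\uparrow\beta_c$. From now on we let $\beta\uparrow\beta_c$ along a sequence on which $\Phi_\beta(n)/n$ converges to some $\ell\geq0$.

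\emph{Case 1: $\ell>0$.} Let $v\in B(o,r)$ and let $\Lambda\supseteq B(o,r)$ be finite. Let $\psi_{\Lambda,\beta}(\sigma)$ be the conditional expectation of $\sigma_o-\sigma_v$ given the spins outside $\Lambda$. This function is the same for all Gibbs measures at $\beta$, and is jointly continuous in $(\beta,\sigma)$ since $J$ is summable. Hence $\Delta_\beta(\Lambda):=\langle|\psi_{\Lambda,\beta}|\rangle_\beta$ converges to $\Delta_{\beta_c}(\Lambda)$ as $\beta\uparrow\beta_c$. The plus and minus states are tail-trivial and give $\sigma_o-\sigma_v$ mean zero. Raoufi's theorem and backward martingale convergence therefore show that $\Delta_{\beta_c}(\Lambda)\to0$ as $\Lambda\uparrow V$.

For $z\notin\Lambda$ we have $|T(o,z)-T(v,z)|=|\langle\psi_{\Lambda,\beta}\,\sigma_z\rangle_\beta|\leq\Delta_\beta(\Lambda)$. Summing over $z\in W_n$ gives
\[
1-\frac{T\one_{W_n}(v)}{\Phi(n)}\leq\frac{|\Lambda|+n\Delta_\beta(\Lambda)}{\Phi(n)}\longrightarrow\frac{\Delta_{\beta_c}(\Lambda)}\ell.
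\]
For large $\Lambda$ the limit is less than $\delta$ for every $v\in B(o,r)$, contradicting Lemma \ref{lem:peak}.

\emph{Case 2: $\ell=0$.} We first claim that, for integers $k$ and $k'$,
\begin{equation}
\label{eq:growth}
\Phi(k')\geq\Bigl(\frac{k'}{Kk}\Bigr)^a\Phi(k)\qquad\text{whenever $n_0\leq k'\leq n$ and $1\leq k\leq k'$.}
\end{equation}
Indeed, let $j$ maximize $\Phi(i)/i^a$ over $1\leq i\leq k'$, so that $j\geq n_0$. We must have $Kj>k'$, as otherwise $j$ would be a $K$-peak smaller than $n$. Thus $\Phi(k')\geq\Phi(j)\geq(j/k)^a\Phi(k)$ gives \eqref{eq:growth}.

Choose an integer $R\geq n_0$ with $(R/K)^a\geq N+1$, and fix $\lambda\in(0,1]$. Since $\Phi(n)\geq\lambda\min\{n,|A_\lambda|\}$ and $\ell=0$, we eventually have $R|A_\lambda|\leq n$. By \eqref{eq:growth},
\[
(N+1)\,m(\lambda)\leq\Phi(R|A_\lambda|)\leq m(\lambda/R)+\frac\lambda R\cdot R|A_\lambda|\leq m(\lambda/R)+m(\lambda).
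\]
Thus we eventually have both $m(\lambda/R)\geq Nm(\lambda)$ and $\Phi(n)\geq Nm(\lambda)$. It follows that $\lambda_j=(NR)^{-j}$, $1\leq j\leq N$, is eventually a ladder with $\Phi(n)\geq Nm(\lambda_*)$, contradicting \eqref{eq:peaks_small}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:amenable}]
By Lemmas \ref{lem:decay_amenable} and \ref{lem:ladders_exist}, there is $C<\infty$ such that every $\beta<\beta_c$ close to $\beta_c$ admits a ladder of length $N$ with $m(\lambda_*)\leq C$. For such $\beta$, let $n$ be a global maximizer of $\Phi_\beta(k)/k^a$. Then $n$ is a $K$-peak, so \eqref{eq:peaks_small} gives $\Phi_\beta(k)\leq k^a\Phi_\beta(n)\leq NCk^a$ for all $k\geq1$. The claim follows by letting $\beta\uparrow\beta_c$.
\end{proof}

\section{Nonamenable graphs}
\label{sec:nonamenable}

We now prove Theorem \ref{thm:nonamenable}. This section uses only Sections \ref{sec:moment} and \ref{sec:harnack}, together with some classical notions from potential theory.

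Let $\beta\in[\beta_c/2,\beta_c)$. The \textbf{capacity} of a finite non-empty set $S\subset V$ is defined by $\capa(S)^{-1}=\min(\nu,T\nu)$, where the minimum is over probability measures $\nu$ on $S$. Let $e_S$ be $\capa(S)$ times a minimizer. The first order conditions for the minimum state that $Te_S\geq1$ on $S$, with equality on the support of $e_S$. Hence \eqref{eq:moment} gives $(Te_S)^2\leq2T(e_S\,Te_S)=2Te_S$, and we obtain the weak maximum principle
\[
Te_S\leq2\qquad\text{everywhere on $V$.}
\]
Define $\Theta=\Theta_\beta=\sup_S|S|/\capa(S)$. Taking $\nu$ uniform shows that $\Theta\leq\chi_\beta<\infty$. If $g$ is a test function and $t>0$, then the set $S=\{Tg\geq t\}$ is finite and satisfies $t\capa(S)\leq(e_S,Tg)\leq2\|g\|_1$. It follows that
\begin{equation}
\label{eq:weak11}
|\{Tg\geq t\}|\leq2\Theta\|g\|_1/t.
\end{equation}
Our task is thus to bound $\Theta$.

\begin{prop}
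\label{prop:Theta}
Let $G$ be nonamenable. There exist $N\geq2$ and $C<\infty$ such that if $\beta\in[\beta_c/2,\beta_c)$ admits a ladder of length $N$ with foot $\lambda_*$, then $\Theta\leq Cm(\lambda_*)$.
\end{prop}

\begin{proof}
Let $P$ be the transition matrix of simple random walk on $G$. It is symmetric, and $\rho:=\|P\|_{2\to2}<1$ by nonamenability. Given a ladder, define matrices $Q$ and $M$ by
\[
Q(v,x)=T(v,x)F_v(x)\qquad\text{and}\qquad M(v,x)=T(v,x)\sum_yP(v,y)F_y(x).
\]
The matrix $Q$ is symmetric with row sums $1$. The row sums of $M$ are $\sum_yP(v,y)TF_y(v)\leq1$. Its column sums are $T(PF_x)(x)$, and these are at most $1$ by \eqref{eq:bathtub}, since $P\one_{A_\lambda(x)}$ takes values in $[0,1]$ and has total mass $|A_\lambda|$. By \eqref{eq:Griffiths}, $M\geq\kappa PQ$ entrywise. Thus $M-\kappa PQ$ is a non-negative matrix whose row and column sums are at most $1-\kappa$, and the Schur test gives
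\[
\|M\|_{2\to2}\leq\kappa\rho+1-\kappa=:\rho'<1.
\]
Note that $\rho'$ depends on neither $\beta$ nor the ladder. Choose $\ell$ with $4(\rho')^\ell\leq1/8$, and then choose $N$ so that $\eta:=4(4N^{-1/2}/\kappa)^{1/2}$ satisfies $\ell\eta\leq1/8$.

Take $S$ with $|S|\geq\Theta\capa(S)/2$, and let $g=e_S/2$ and $h=Tg$. Then $h\leq1$ everywhere, $h\geq1/2$ on $S$, and $\|g\|_1\leq|S|/\Theta$. The function $\psi=T^{\geq\lambda_*}g$ has $\|\psi\|_1\leq m(\lambda_*)|S|/\Theta$. Averaging the mean value inequality over the neighbours $y$ of each vertex $v$ gives $h\leq Mh+\psi+\eta$, and iterating gives
\[
h\leq M^\ell h+\sum_{i=0}^{\ell-1}M^i\psi+\ell\eta.
\]
By \eqref{eq:weak11}, the set $S'=\{h\geq1/8\}$ has $|S'|\leq16|S|$. Since $h\leq1/8+\one_{S'}$, we have
\[
(\one_S,M^\ell h)\leq\frac{|S|}8+(\rho')^\ell|S|^{1/2}|S'|^{1/2}\leq\frac{|S|}4.
\]
Summing the iterated inequality over $S$ therefore yields
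\[
\frac{|S|}2\leq\frac{|S|}4+\frac{\ell\,m(\lambda_*)|S|}\Theta+\frac{|S|}8,
\]
so that $\Theta\leq8\ell\,m(\lambda_*)$.
\end{proof}

When $G$ is unimodular the next lemma follows from \cite{HutIsing}. We give a proof that applies in general. Its last step is the growth argument of \cite{HutExp}, which was adapted to the Ising model in \cite{RaoExp}.

\begin{lemma}
\label{lem:decay_nonamenable}
If $G$ is nonamenable then $T_{\beta_c}$ decays.
\end{lemma}

\begin{proof}
Choose $\beta_i\uparrow\beta_c$ such that $m_{\beta_i}(\lambda)/m_{\beta_i}(\theta)$ converges in $[0,\infty]$ for all rational $\lambda,\theta\in(0,1]$. We claim that there is $\theta\in(0,1]$ such that
\begin{equation}
\label{eq:bounded_ratios}
\sup_im_{\beta_i}(\lambda)/m_{\beta_i}(\theta)<\infty\qquad\text{for every $\lambda\in(0,1]$.}
\end{equation}
If not, take $N$ from Proposition \ref{prop:Theta} and choose rationals $\lambda_1,\ldots,\lambda_{N+1}$ in turn so that $m_{\beta_i}(\lambda_j)/m_{\beta_i}(\lambda_{j-1}/N)\to\infty$ for each $j$. For large $i$ the first $N$ of these form a ladder at $\beta_i$. Then \eqref{eq:weak11} with $g=\one_o$ and Proposition \ref{prop:Theta} give
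\[
m_{\beta_i}(\lambda_{N+1})\leq|A_{\lambda_{N+1}}|\leq2\Theta/\lambda_{N+1}\leq2C\,m_{\beta_i}(\lambda_N/N)/\lambda_{N+1},
\]
contradicting the choice of $\lambda_{N+1}$. This proves \eqref{eq:bounded_ratios}.

Next, suppose that $x_1,\ldots,x_n$ satisfy $T_{\beta_c}(o,x_j)>\delta>0$ for all $j$ and $T_{\beta_c}(x_j,x_k)<\theta^2$ for all $j\neq k$. By \eqref{eq:Griffiths}, at $\beta_i$ with $i$ large the sets $A_\theta(x_j)$ are disjoint subsets of $A_{\delta\theta}(o)$. Thus \eqref{eq:bounded_ratios} bounds $n$ in terms of $\delta$. By Ramsey's theorem, every sequence $(x_j)$ with $\inf_jT_{\beta_c}(o,x_j)>0$ therefore has a subsequence along which $T_{\beta_c}(x_j,x_k)\geq\theta^2$ for all $j,k$.

Suppose now that $T_{\beta_c}$ does not decay. Then there are $\gamma_j\in\Gamma$ with $\gamma_jo\to\infty$ and $\inf_jT_{\beta_c}(o,\gamma_jo)>0$. Fix $v\in V$. By \eqref{eq:Griffiths} we also have $\inf_jT_{\beta_c}(o,\gamma_jv)>0$. Passing to a subsequence, we may assume that $T_{\beta_c}(\gamma_jo,\gamma_ko)\geq\theta^2$ and $T_{\beta_c}(\gamma_jv,\gamma_kv)\geq\theta^2$ for all $j,k$. Writing $\zeta_k=\gamma_1^{-1}\gamma_k$, the Griffiths inequalities give
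\begin{equation}
\label{eq:fourpoint}
\langle\sigma_o\sigma_v\sigma_{\zeta_ko}\sigma_{\zeta_kv}\rangle_{\beta_c}\geq T_{\beta_c}(o,\zeta_ko)\,T_{\beta_c}(v,\zeta_kv)\geq\theta^4.
\end{equation}

The left side of \eqref{eq:fourpoint} converges to $T_{\beta_c}(o,v)^2$, by the following standard argument. For an edge $e=\{x,y\}$ write $\sigma_e=\sigma_x\sigma_y$, and for a finite set of edges $D$ let $Y_D=\exp[-\beta_c\sum_{e\in D}J(e)\sigma_e]$. Each $\sigma_e$ is an affine function of $Y_{\{e\}}$. Multiplying along a simple path from $o$ to $v$, we can write $\sigma_o\sigma_v$ as a finite sum $\sum_Dc_DY_D$, and then $\sigma_{\zeta_ko}\sigma_{\zeta_kv}=\sum_Dc_DY_{\zeta_kD}$. The ratio $\langle\sigma_o\sigma_vY_{\zeta_kD}\rangle_{\beta_c}/\langle Y_{\zeta_kD}\rangle_{\beta_c}$ is the free two-point function with the couplings on $\zeta_kD$ removed. For any finite $\Lambda\ni o,v$ it lies between $\langle\sigma_o\sigma_v\rangle_{\Lambda,\beta_c}$ and $T_{\beta_c}(o,v)$ once $k$ is large, so it converges to $T_{\beta_c}(o,v)$. Since $\langle Y_{\zeta_kD}\rangle_{\beta_c}=\langle Y_D\rangle_{\beta_c}$, the claimed convergence follows.

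We conclude that $T_{\beta_c}(o,v)\geq\theta^2$ for every $v\in V$. By nonamenability there is $b>1$ with $|B(o,n)|\geq b^n$ for all $n$. Choose $r$ with $b^r\theta^2>2$, and then $\beta\in[\beta_c/2,\beta_c)$ with $T_\beta(o,\cdot)\geq\theta^2/2$ on $B(o,r)$. By \eqref{eq:Griffiths}, $\chi_\beta\geq|B(o,nr)|(\theta^2/2)^n$ for every $n$, which contradicts $\chi_\beta<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonamenable}]
By Lemmas \ref{lem:decay_nonamenable} and \ref{lem:ladders_exist} and Proposition \ref{prop:Theta}, $\Theta_\beta$ stays bounded as $\beta\uparrow\beta_c$. Taking $g=\one_o$ in \eqref{eq:weak11} shows that the $k$th largest value of $T_\beta(o,\cdot)$ is at most $2\Theta_\beta/k$. Summing over $k\leq n$ and letting $\beta\uparrow\beta_c$ gives $\Phi_{\beta_c}(n)=O(\log n)$.

For the operator bound, let $g$ be a test function and let $S=\{Tg\geq t\}$. Since $T$ is a covariance matrix, Cauchy--Schwarz gives $t\capa(S)\leq(e_S,Tg)\leq\capa(S)^{1/2}(g,Tg)^{1/2}$. Hence
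\[
|\{Tg\geq t\}|\leq\Theta\,\|T\|_{2\to2}\,\|g\|_2^2/t^2.
\]
Let $1<q<2$ and write $1/q=1-s/2$. Marcinkiewicz interpolation between this bound and \eqref{eq:weak11} gives
\[
\|T\|_{q\to q}\leq C_q\,\Theta^{1-s/2}\,\|T\|_{2\to2}^{s/2}.
\]
As $T$ is symmetric, the Riesz--Thorin theorem gives $\|T\|_{2\to2}\leq\|T\|_{q\to q}\leq\chi_\beta<\infty$. We can therefore rearrange to obtain $\|T\|_{2\to2}\leq\|T\|_{q\to q}\leq C_q^q\,\Theta$. Letting $\beta\uparrow\beta_c$ proves the claim for $1<q\leq2$, and the case $q>2$ follows by duality.
\end{proof}

We close with a question. Once $T_{\beta_c}$ is known to decay, the only property of the Ising model that we used and that percolation is not known to share is Proposition \ref{prop:moment}.

\begin{question}
Does the two-point matrix of subcritical Bernoulli percolation on a transitive graph satisfy \eqref{eq:moment_h}? If so, the arguments above would give a non-perturbative approach to the conjecture of \cite{HutL2} that large volume growth implies the triangle condition.
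\end{question}

\begin{thebibliography}{99}
\small

\bibitem{Aiz} M.~Aizenman. Geometric analysis of $\varphi^4$ fields and Ising models. I, II. \emph{Comm. Math. Phys.} 86:1--48, 1982.

\bibitem{ABF} M.~Aizenman, D.~J. Barsky, and R.~Fern\'andez. The phase transition in a general class of Ising-type models is sharp. \emph{J. Stat. Phys.} 47:343--374, 1987.

\bibitem{ADC} M.~Aizenman and H.~Duminil-Copin. Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models. \emph{Ann. of Math.} 194:163--235, 2021.

\bibitem{AF} M.~Aizenman and R.~Fern\'andez. On the critical behavior of the magnetization in high-dimensional Ising models. \emph{J. Stat. Phys.} 44:393--454, 1986.

\bibitem{AG} M.~Aizenman and R.~Graham. On the renormalized coupling constant and the susceptibility in $\varphi^4_4$ field theory and the Ising model in four dimensions. \emph{Nuclear Phys. B} 225:261--288, 1983.

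\bibitem{BGT} E.~Breuillard, B.~Green, and T.~Tao. The structure of approximate groups. \emph{Publ. Math. IH\'ES} 116:115--221, 2012.

\bibitem{Car} P.~K. Carolino. \emph{The structure of locally compact approximate groups}. PhD thesis, UCLA, 2015.

\bibitem{DC} H.~Duminil-Copin. Lectures on the Ising and Potts models on the hypercubic lattice. arXiv:1707.00520, 2017.

\bibitem{DGRSY} H.~Duminil-Copin, S.~Goswami, A.~Raoufi, F.~Severo, and A.~Yadin. Existence of phase transition for percolation using the Gaussian free field. \emph{Duke Math. J.} 169:3539--3563, 2020.

\bibitem{DMPS} H.~Duminil-Copin, A.~Markar, R.~Panis, and G.~Slade. A random walk approach to high-dimensional critical phenomena. arXiv:2605.21438, 2026.

\bibitem{DCT} H.~Duminil-Copin and V.~Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. \emph{Comm. Math. Phys.} 343:725--745, 2016.

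\bibitem{FILS} J.~Fr\"ohlich, R.~Israel, E.~H. Lieb, and B.~Simon. Phase transitions and reflection positivity. I. \emph{Comm. Math. Phys.} 62:1--34, 1978.

\bibitem{FSS} J.~Fr\"ohlich, B.~Simon, and T.~Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} 50:79--95, 1976.

\bibitem{HutExp} T.~Hutchcroft. Critical percolation on any quasi-transitive graph of exponential growth has no infinite clusters. \emph{C. R. Math. Acad. Sci. Paris} 354:944--947, 2016.

\bibitem{HutHyp} T.~Hutchcroft. Percolation on hyperbolic graphs. \emph{Geom. Funct. Anal.} 29:766--810, 2019.

\bibitem{HutTrees} T.~Hutchcroft. Statistical physics on a product of trees. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 55:1001--1010, 2019.

\bibitem{HutL2} T.~Hutchcroft. The $L^2$ boundedness condition in nonamenable percolation. \emph{Electron. J. Probab.} 25:1--27, 2020.

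\bibitem{HutIsing} T.~Hutchcroft. Continuity of the Ising phase transition on nonamenable groups. \emph{Comm. Math. Phys.} 404:227--286, 2023.

\bibitem{KR} A.~Klein and B.~Russo. Sharp inequalities for Weyl operators and Heisenberg groups. \emph{Math. Ann.} 235:175--194, 1978.

\bibitem{LL} E.~H. Lieb and M.~Loss. \emph{Analysis}. Second edition, American Mathematical Society, 2001.

\bibitem{OAI} OpenAI. Nonuniqueness of percolation on nonamenable quasi-transitive graphs. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{RaoExp} A.~Raoufi. The critical Ising model on amenable graphs of exponential growth. \emph{Enseign. Math.} 64:305--314, 2018.

\bibitem{RaoGibbs} A.~Raoufi. Translation-invariant Gibbs states of the Ising model: general setting. \emph{Ann. Probab.} 48:760--777, 2020.

\bibitem{Sak} A.~Sakai. Lace expansion for the Ising model. \emph{Comm. Math. Phys.} 272:283--344, 2007.

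\bibitem{Sch} R.~H. Schonmann. Multiplicity of phase transitions and mean-field criticality on highly non-amenable graphs. \emph{Comm. Math. Phys.} 219:271--322, 2001.

\bibitem{SW} P.~M. Soardi and W.~Woess. Amenability, unimodularity, and the spectral radius of random walks on infinite graphs. \emph{Math. Z.} 205:471--486, 1990.

\bibitem{Tao} T.~Tao. Product set estimates for non-commutative groups. \emph{Combinatorica} 28:547--594, 2008.

\bibitem{TT} R.~Tessera and M.~C.~H. Tointon. A finitary structure theorem for vertex-transitive graphs of polynomial growth. \emph{Combinatorica} 41:263--298, 2021.

\bibitem{Tro} V.~I. Trofimov. Graphs with polynomial growth. \emph{Math. USSR-Sb.} 51:405--417, 1985.

\bibitem{Wu} C.~C. Wu. Ising models on hyperbolic graphs. II. \emph{J. Stat. Phys.} 100:893--904, 2000.

\end{thebibliography}

\end{document}
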